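\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\newtheorem*{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ad}{\operatorname{ad}} \nc{\Hom}{\operatorname{Hom}}
\nc{\End}{\operatorname{End}} \nc{\Id}{\operatorname{Id}}
\nc{\fg}{\mathfrak g} \nc{\fk}{\mathfrak k} \nc{\fp}{\mathfrak p}
\nc{\fa}{\mathfrak a} \nc{\fm}{\mathfrak m} \nc{\fn}{\mathfrak n}
\nc{\fh}{\mathfrak h} \nc{\ft}{\mathfrak t} \nc{\fu}{\mathfrak u}
\nc{\fb}{\mathfrak b} \nc{\fl}{\mathfrak l} \nc{\fq}{\mathfrak q}
\nc{\CC}{\mathbb C} \nc{\RR}{\mathbb R}
\nc{\sB}{\mathscr B} \nc{\sM}{\mathscr M} \nc{\sH}{\mathscr H}
\nc{\sE}{\mathscr E} \nc{\sO}{\mathscr O}

\begin{document}

\title[Zhelobenko Invariants for Symmetric Pairs]{Zhelobenko Invariants for Symmetric Pairs, the Lepowsky Map and the Paley-Wiener Theorem}
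\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract} Let $\fg=\fk\oplus\fa\oplus\fn$ be the complexified Iwasawa decomposition of a real semisimple Lie algebra. In 1973 Lepowsky embedded the centralizer $U(\fg)^K$ in $U(\fk)^M\otimes U(\fa)$. Kostant and Tirao described the image after localization and completion. Tirao, Brega and Cagliero determined it exactly, case by case, in real rank one.

We determine the image for every real semisimple Lie algebra. It is the set of invariants of explicit Zhelobenko operators attached to the simple roots of the complex Lie algebra $\fg$. The same holds for $(V\otimes U(\fg))^K$, for any finite dimensional $K$ module $V$.

We also extend to all symmetric pairs, and all pairs of $K$-types, Joseph's description of the image of the Harish-Chandra map. It follows that the Arthur-Campoli relations in the Paley-Wiener theorem are generated in real rank one. For a split group they reduce to one explicit divisibility and symmetry condition for each simple root.

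\section{Introduction}

Vector spaces and Lie algebras are complex unless they carry the subscript $\RR$.

\subsection{}\label{1.1}

Let $\fg$ be a semisimple Lie algebra and $V$ a finite dimensional $\fg$ module. Khoroshkin, Nazarov and Vinberg \cite{KNV} showed that the generalized Harish-Chandra map identifies $(V\otimes U(\fg))^\fg$ with the invariants of the Zhelobenko operators. Joseph \cite[Thm. 2.4]{J} obtained the corresponding result for the ordinary Harish-Chandra map. This exact knowledge of the image, lower order terms included, is what led to the proof of the Kostant Clifford algebra conjecture \cite{J,AM}.

These theorems concern the symmetric pair $(\fg\times\fg,\fg)$, that is to say complex groups. For a general real group the description of such images is an old problem. It has an algebraic form (\ref{1.4}) and an analytic form (\ref{1.6}). We treat both.

\subsection{}\label{1.2}

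Let $\fg=\fk\oplus\fp$ be the complexified Cartan decomposition of a real form $\fg_\RR$ of $\fg$, with involution $\theta$. Let $\fg=\fk\oplus\fa\oplus\fn$ be a complexified Iwasawa decomposition. Let $K$ be a connected reductive algebraic group with Lie algebra $\fk$, acting on $\fg$ with differential $\ad$. Let $M$ be the centralizer of $\fa$ in $K$ and $\fm=\fm^-\oplus\ft\oplus\fm^+$ a triangular decomposition of its Lie algebra.

Set $\fh=\ft\oplus\fa$ and $\fu=\fm^+\oplus\fn$. Then $\fb=\fh\oplus\fu$ is a Borel subalgebra of $\fg$. Let $\fu^-$ be the opposed nilradical, $\alpha_i:i\in I$ the simple roots and $(x_i,h_i,y_i)$ the corresponding s-triples, with $x_i\in\fu$. The simple reflections $s_i$ generate the Weyl group $W$ of $(\fg,\fh)$. It acts on $\fh^*$ by $w.\lambda=w(\lambda+\rho)-\rho$, where $\rho$ is the half sum of the positive roots, and hence on $S(\fh)$. The centre $Z(\fg)$ of $U(\fg)$ identifies with $S(\fh)^{W.}$.

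Call $i\in I$ \textit{compact} if $\alpha_i$ vanishes on $\fa$, \textit{real} if it vanishes on $\ft$, and \textit{complex} otherwise.

\subsection{}\label{1.3}

The decomposition $U(\fg)=U(\fk)U(\fa)\oplus U(\fg)\fn$ defines an $M$ equivariant projection $\varphi:U(\fg)\rightarrow U(\fk)\otimes S(\fa)$. From now on $V$ is a finite dimensional $K$ module. The \textit{Lepowsky map} is
$$\Phi=\Id\otimes\varphi:(V\otimes U(\fg))^K\longrightarrow \sB:=(V\otimes U(\fk))^M\otimes S(\fa).$$
For $b\in\sB$ and $\lambda\in\fh^*$, let $b(\lambda)\in V\otimes U(\fk)$ denote the value of $b$ at $\lambda|_\fa$.

When $V$ is trivial, $\Phi$ is an injective antihomomorphism of algebras \cite{L}. The interest of $U(\fg)^K$ is that a simple Harish-Chandra module is determined by the action of this algebra on any one of its non-zero $K$-isotypic components.

\subsection{}\label{1.4}

The problem is to find $\Phi(U(\fg)^K)$. Kostant and Tirao \cite{KT} showed that its elements commute with the Kunze-Stein intertwining operators. They proved that this characterizes the image after a suitable localization and completion.

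Tirao \cite{T} derived further equations from embeddings of Verma modules. The resulting conditions were shown to be sufficient for $SO(n,1)$ and $SU(n,1)$ \cite{T,BCT2}, for $Sp(n,1)$ \cite{BCT1} and for the rank one form of $F_4$ \cite{BCT3}. These proofs use computations special to each family. To my knowledge the problem has remained open in higher rank.

\subsection{}\label{1.5}

We attach an explicit Zhelobenko operator $\xi_i$ to each real or complex $i\in I$, by formulae $(2)$ and $(3)$ below. Let $\Xi$ be the set of these operators. Our first main result (Theorem \ref{4.3}) is that
$$\Phi\big((V\otimes U(\fg))^K\big)=\sB^\Xi$$
for every $\fg_\RR$ and every $V$. The proof does not use the classification of real forms.

\subsection{}\label{1.6}

Arthur's Paley-Wiener theorem \cite{A} describes the Fourier transforms of the $K$-finite test functions on a real reductive group. They must satisfy \textit{every} linear relation which holds between the derivatives of matrix coefficients of the principal series. These Arthur-Campoli relations first appeared in real rank one \cite{C}, and the theorem does not say what they are. Delorme's equivalent conditions \cite{D2,BSo} involve all submodules of all finite sums of derived principal series.

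Explicit conditions are known for $SL_2(\RR)$ \cite{EM}, for complex groups \cite{Z}, and for groups with one conjugacy class of Cartan subgroups \cite{D1}. They are also known when one of the two $K$-types is trivial \cite{H}. See \cite{OP} for recent work on hyperbolic spaces of dimensions two and three.

Our second main result (Theorem \ref{5.4}) extends \cite[Thm. 2.4]{J} to all symmetric pairs and all pairs of $K$-types. We deduce that every Arthur-Campoli relation is a sum of relations attached to the simple restricted roots (Proposition \ref{6.3}). This yields a Paley-Wiener theorem with one condition for each such root (Theorem \ref{6.5}). For split groups, $SL_n(\RR)$ for example, the condition is given in closed form (Corollary \ref{6.6}).

\subsection{}\label{1.7}

Several ideas are borrowed. For complex roots the basic identity of Section 3 is, up to notation, Tirao's system of equations \cite{T}. Restricting an intertwiner to a Verma submodule is also how the dynamical Weyl group is defined \cite{EV}. A link between that group and differential operators on the base affine space occurs in Ginzburg and Riche \cite{GR}. What is new in Section 4 is that the equations force a differential operator, defined at first only on the open orbit, to extend to the whole base affine space.

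Section 5 adapts the method of \cite{KNV}, namely passage to leading terms followed by a codimension two argument. For special $K$-types there are earlier results of Kostant \cite{K} and Oda \cite{O}. The translation in \ref{6.2} is essentially contained in \cite{BSo}.

\section{The Zhelobenko Operators of a Symmetric Pair}

\subsection{}\label{2.1}

Let $\sM(\lambda)$ be the Verma module with highest weight vector $v_\lambda$, and $L(\lambda)$ its simple quotient. Since $\fg=\fk+\fb$ and $\fk\cap\fb=\ft\oplus\fm^+$, we have an isomorphism of $\fk$ modules
$$\sM(\lambda)=U(\fk)\otimes_{U(\ft\oplus\fm^+)}\CC v_\lambda. \eqno{(1)}$$

If $b=\sum v_r\otimes u_r\in V\otimes U(\fk)$ and $w$ lies in a $\fk$ module $E$, we write $bw=\sum v_r\otimes u_rw\in V\otimes E$. Let $\ad$ also denote the diagonal action of $\fk$ on $V\otimes U(\fk)$. Then
$$x(bw)=((\ad x)b)w+b(xw),\quad\forall x\in\fk.$$
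We use the same notation for elements of $V\otimes U(\fg)$ acting on $\fg$ modules.

\begin{lemma} Take $b\in(V\otimes U(\fk))^\fm$.

(i) For each $\lambda$ there is a unique $\fk$ map $\sM(\lambda)\rightarrow V\otimes\sM(\lambda)$ sending $v_\lambda$ to $bv_\lambda$.

(ii) Fix $\nu\in\fa^*$. If $bv_\lambda=0$ for all $\lambda$ with $\lambda|_\fa=\nu$, then $b=0$.
\end{lemma}

\begin{proof} The vector $bv_\lambda$ is killed by $\fm^+$ and has $\ft$ weight $\lambda|_\ft$. Thus (i) follows from $(1)$.

For (ii), let $E$ be a finite dimensional $K$ module. It is generated over $\fm$ by $\ft$ weight vectors killed by $\fm^+$. By $(1)$ each of these is the image under a $\fk$ map of some $v_\lambda$ with $\lambda|_\fa=\nu$. Hence the $\fm$ map $w\mapsto bw$ vanishes on $E$. Such modules $E$ separate the elements of $U(\fk)$, so $b=0$.
\end{proof}

\subsection{}\label{2.2}

Suppose $i$ is real. Then $h_i\in\fa$, so $s_i.$ acts on $S(\fa)$. We may scale $x_i$ so that $\theta x_i=-y_i$. Set
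$$z_i=\sqrt{-1}\,(x_i-y_i)\in\fk.$$
In the $\mathfrak{sl}(2)$ spanned by the s-triple, $z_i$ is conjugate to $h_i$. It commutes with $\fm$, since $\alpha_i$ vanishes on $\ft$ and so is orthogonal to the compact simple roots.

The element $\exp(\pi\sqrt{-1}\,z_i)$ of $K$ acts on $\fg$ as $\exp(\pi\sqrt{-1}\ad h_i)$, and therefore lies in $M$. Consequently each $b\in\sB$ is a finite sum
$$b=\sum_{k\in\mathbb Z}b_k,\qquad(\ad z_i)b_k=2k\,b_k,$$
and the $b_k$ are $\fm$ invariant. With $\epsilon$ the sign of $k$, set
$$\psi_{k,i}=\prod_{j=0}^{|k|-1}(h_i-\epsilon z_i-2j)\in\CC[z_i]\otimes S(\fa).$$

Now $V\otimes U(\fk)\otimes S(\fa)$ is a free right module over the polynomial ring $\CC[z_i]\otimes S(\fa)$. After extending scalars to the fraction field, define
$$\xi_i(b)=\sum_{k}(s_i.b_k)\,\frac{\psi_{k,i}}{s_i.\psi_{k,i}}. \eqno{(2)}$$

The polynomials $\psi_{k,i}$ and $s_i.\psi_{k,i}$ are coprime. Thus $\xi_i(b)=b$ if and only if for each $k$ we can write $b_k=c_k\psi_{k,i}$ with $c_k\in V\otimes U(\fk)\otimes S(\fa)^{s_i.}$. This has the same shape as the condition in \cite[2.3]{J}.

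\subsection{}\label{2.3}

Suppose $i$ is complex, and set
$$z_i=y_i+\theta y_i\in\fk.$$
The element $y_i$ commutes with $x_j$ for all compact $j$, and $\theta$ fixes $\fm$ pointwise. Hence $z_i$ commutes with $\fm^+$. Its $\ft$ weight is $-\alpha_i|_\ft\neq0$, so $\ad z_i$ is locally nilpotent on $V\otimes U(\fk)$.

By $(1)$, for every $\mu\in\fh^*$ there is a $\fk$ map $\sM(\mu)\rightarrow\sM(\mu+\alpha_i)$ with $v_\mu\mapsto z_iv_{\mu+\alpha_i}$. It is injective, because on associated graded modules it is multiplication by a non-zero element of the domain $S(\fk/(\ft\oplus\fm^+))$. We regard these maps as inclusions of $\fk$ modules. In the union of the $\sM(\mu+j\alpha_i):j\geq0$, we write $z_i^{-j}v_\mu$ for $v_{\mu+j\alpha_i}$.

For $b\in\sB$ define the finite sum
$$\xi_i(b)(\mu)=\sum_{j\geq0}\binom{-\mu(h_i)-1}{j}\,\big((\ad z_i)^jb\big)(s_i.\mu)\;z_i^{-j}v_\mu. \eqno{(3)}$$
By Lemma \ref{2.1}(ii) we may identify $b$ with the family $\mu\mapsto b(\mu)v_\mu$. Accordingly $b$ is called $\xi_i$ invariant if $\xi_i(b)(\mu)=b(\mu)v_\mu$ for all $\mu$.

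If $(\ad z_i)^{N+1}b=0$, both sides lie in $V\otimes\sM(\mu+N\alpha_i)=V\otimes U(\fu^-)$ and depend polynomially on $\mu$. Invariance is therefore a single polynomial identity.

\section{The Basic Identity}

\subsection{}\label{3.1}

Fix $b\in\sB$. Let $T_\lambda:\sM(\lambda)\rightarrow V\otimes\sM(\lambda)$ be the $\fk$ map sending $v_\lambda$ to $b(\lambda)v_\lambda$.

Suppose that $n:=\lambda(h_i)+1$ is a positive integer. Then $y_i^nv_\lambda$ is a highest weight vector of a submodule of $\sM(\lambda)$ isomorphic to $\sM(s_i.\lambda)$. By $(1)$ it generates this submodule over $\fk$. Thus $T_\lambda$ restricts to $T_{s_i.\lambda}$ exactly when
$$T_\lambda(y_i^nv_\lambda)=b(s_i.\lambda)\,y_i^nv_\lambda. \eqno{(4)}$$
We say that $b$ satisfies the \textit{basic identity} for $i$ if $(4)$ holds for all such $\lambda$.

\subsection{}\label{3.2}

\begin{prop} For $i$ compact the basic identity always holds. For $i$ real or complex it holds if and only if $b$ is $\xi_i$ invariant.
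\end{prop}

\begin{proof} If $i$ is compact, then $y_i\in\fm$ and $b(s_i.\lambda)=b(\lambda)$. So $(4)$ follows from the $\fm$ invariance of $b$.

Let $i$ be complex. The bracket $[y_i,\theta y_i]$ lies in $\fp$ and commutes with $\fa$, so lies in $\fa$. Its $\ft$ weight is $-2\alpha_i|_\ft\neq0$, so it vanishes. Since $\theta y_i\in\fn$, we obtain $y_i^nv_\lambda=z_i^nv_\lambda$. By the binomial theorem $(4)$ becomes
$$\sum_j\binom nj\big((\ad z_i)^jb\big)(\lambda)\,z_i^{n-j}v_\lambda=b(s_i.\lambda)\,z_i^nv_\lambda.$$
Put $\mu=s_i.\lambda=\lambda-n\alpha_i$. Then $n=-\mu(h_i)-1$ and $z_i^{n-j}v_\lambda=z_i^{-j}v_\mu$. So the equation reads $\xi_i(b)(\mu)=b(\mu)v_\mu$. The $\mu$ which occur are Zariski dense in $\fh^*$, and the assertion follows.

Let $i$ be real. The $\mathfrak{sl}(2)$ Verma module $\CC[y_i]v_\lambda$ is free over $\CC[z_i]$ on $v_\lambda$, and $y_i^nv_\lambda$ corresponds to a polynomial of degree $n$. This polynomial annihilates the simple quotient of dimension $n$, on which $z_i$ has the eigenvalues $n-1,n-3,\ldots,1-n$. Hence $y_i^nv_\lambda$ is a non-zero multiple of $q_n(z_i)v_\lambda$, where
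$$q_n(z)=\prod_{j=0}^{n-1}(z+n-1-2j).$$
Thus $(4)$ becomes
$$\sum_kb_k(\lambda)q_n(z_i+2k)v_\lambda=\sum_kb_k(s_i.\lambda)q_n(z_i)v_\lambda.$$
Here $\lambda|_\ft$ is arbitrary, so Lemma \ref{2.1}(ii) allows us to remove $v_\lambda$. Separating the eigenvalues of $\ad z_i$, we find that the basic identity is equivalent to
$$b_k(\lambda)q_n(z_i+2k)=b_k(s_i.\lambda)q_n(z_i), \eqno{(5)}$$
for all $k$, all $n\geq1$ and all $\lambda$ with $\lambda(h_i)=n-1$.

For such $\lambda$ one has, in $\CC[z_i]$,
$$q_n(z_i+2k)\,\psi_{k,i}(\lambda)=q_n(z_i)\,\psi_{k,i}(s_i.\lambda).$$
Indeed for $k\geq0$ both sides equal $(-1)^k\prod_{j=0}^{n+k-1}(z_i-n+1+2j)$. The case $k<0$ follows on changing the sign of $z_i$. As $V\otimes U(\fk)$ is torsion-free over $\CC[z_i]$, equation $(5)$ is equivalent to
$$b_k(\lambda)\psi_{k,i}(s_i.\lambda)=b_k(s_i.\lambda)\psi_{k,i}(\lambda).$$
By Zariski density this says that $\xi_i(b)=b$.
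\end{proof}

\section{The Image of the Lepowsky Map}

\subsection{}\label{4.1}

Let $G$ be the adjoint group of $\fg$ and $B=HU$ the Borel subgroup with Lie algebra $\fh\oplus\fu$. The kernel of $K\rightarrow G$ is a finite normal subgroup of $K$, which lies in $M$ and acts trivially on $U(\fg)$. Replacing $V$ by its invariants under this kernel changes neither $(V\otimes U(\fg))^K$ nor $\sB$. So in this section we assume $K\subset G$.

The base affine space $X=G/U$ is quasi-affine. One has $\CC[X]=\oplus_\lambda L(\lambda)^*$, the sum being over the dominant characters of $H$. Here $\zeta\in L(\lambda)^*$ corresponds to the function $f_\zeta(gU)=\zeta(gv_\lambda)$.

Set $\widetilde U=U(\fg)\otimes_{Z(\fg)}S(\fh)$. For $\tilde u=\sum u_r\otimes p_r$, let $\tilde u(\lambda)=\sum p_r(\lambda)u_r$. This is a well-defined operator on any module having the central character of $\sM(\lambda)$. The group $W$ acts on $\widetilde U$ through its translated action on $S(\fh)$. By averaging, its invariants are $U(\fg)$.

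We need the following form of the theorem on global sections of twisted differential operators \cite{BB,BoB}.

\medskip

\textit{The algebra $\widetilde U$ acts faithfully on $\oplus_\lambda L(\lambda)$, where $\tilde u$ acts on $L(\lambda)$ by $\tilde u(\lambda)$. The transposes of these operators are exactly the algebraic differential operators on $X$ which commute with the right action of $H$.}

\subsection{}\label{4.2}

\begin{prop} Suppose that $b\in\sB$ satisfies the basic identity for all $i\in I$. Then there exists $\tilde u\in(V\otimes\widetilde U)^K$ such that $T_\lambda=\tilde u(\lambda)$ on $\sM(\lambda)$, for all $\lambda\in\fh^*$.
\end{prop}

\begin{proof} We first construct a differential operator on an open subset of $X$.

The group $K\times H$ acts on $X$ by $(k,h)gU=kghU$. The orbit $X^\circ$ of the base point is open, because $\fk+\fb=\fg$. The stabilizer consists of the pairs $(m,\bar m^{-1})$, where $m\in K\cap B$ and $\bar m$ is its image in $H=B/U$.

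Let $Q\supset B$ be the parabolic subgroup with Lie algebra $\fm\oplus\fa\oplus\fn$. Then $\theta Q$ is opposed to $Q$, and $Q\cap\theta Q$ is the centralizer of $\fa$. Hence $K\cap B\subset M$.

A local function $f$ on $X^\circ$ is the same as a local function $\tilde f(k,h)=f(khU)$ on $K\times H$ which is right invariant under the stabilizer. Write $b=\sum v_r\otimes u_r\otimes p_r$, and let $u_r\otimes p_r$ act as a left invariant differential operator on $K\times H$. Since $b$ is $M$ invariant, the $V$ valued function
$$(k,h)\mapsto\sum_r\big((u_r\otimes p_r)\tilde f\big)(k,h)\;kv_r$$
is again right invariant under the stabilizer. This defines a differential operator $D:\sO_{X^\circ}\rightarrow V\otimes\sO_{X^\circ}$ commuting with $H$.

Next we show that $D$ extends to $X$. Let $\lambda$ be a dominant character of $H$. The kernel of $\sM(\lambda)\rightarrow L(\lambda)$ is the sum of the submodules $\sM(s_i.\lambda)$. By the basic identity $T_\lambda$ passes to a $\fk$ map $\bar T_\lambda:L(\lambda)\rightarrow V\otimes L(\lambda)$. This is a $K$ map, since $K$ is connected. For $\zeta\in L(\lambda)^*$ we obtain
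$$(Df_\zeta)(khU)=h^\lambda\,(\Id\otimes\zeta)\big(k\,(b(\lambda)v_\lambda)\big)=(\Id\otimes\zeta)\big(\bar T_\lambda(khv_\lambda)\big). \eqno{(6)}$$

The right hand side is the restriction of a regular function on $X$. Thus each component of $D$, taken with respect to a basis of $V$, preserves $\CC[X]$. It is then a differential operator of the ring $\CC[X]$, and so preserves each localization $\CC[X]_f$. As $X$ is quasi-affine, it is covered by affine open sets having such coordinate rings. Hence $D$ is regular on $X$.

By \ref{4.1} and $(6)$ there is a unique $\tilde u\in V\otimes\widetilde U$ with $\tilde u(\lambda)=\bar T_\lambda$ on $L(\lambda)$, for all dominant characters $\lambda$. By uniqueness $\tilde u$ is $K$ invariant.

Finally $\lambda\mapsto\tilde u(\lambda)v_\lambda-b(\lambda)v_\lambda\in V\otimes\sM(\lambda)$ is a polynomial map from $\fh^*$ to a finite dimensional subspace of $V\otimes U(\fu^-)$. This subspace injects into $V\otimes L(\lambda)$ when all the $\lambda(h_i)$ are large. So the map vanishes on a Zariski dense set, hence everywhere. The $\fk$ maps $\tilde u(\lambda)$ and $T_\lambda$ agree on $v_\lambda$, and by $(1)$ they are equal.
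\end{proof}

\subsection{}\label{4.3}

Let $\sB^\Xi$ be the set of $b\in\sB$ which are $\xi_i$ invariant for all real and all complex $i\in I$.

\begin{thm} For every real semisimple Lie algebra and every finite dimensional $K$ module $V$, the map $\Phi$ is a bijection of $(V\otimes U(\fg))^K$ onto $\sB^\Xi$. In particular it is an anti-isomorphism of $U(\fg)^K$ onto $(U(\fk)^M\otimes S(\fa))^\Xi$.
\end{thm}

\begin{proof} Take $u\in(V\otimes U(\fg))^K$ and set $b=\Phi(u)$. If $w$ is a highest weight vector of weight $\mu$ in any $\fg$ module, then $uw=b(\mu)w$. Taking $w=v_\lambda$ shows that $T_\lambda$ is the action of $u$. Taking $w=y_i^nv_\lambda$ then gives $(4)$. Thus $b\in\sB^\Xi$ by Proposition \ref{3.2}. If $b=0$, then $u$ annihilates every Verma module, and so $u=0$.

Conversely take $b\in\sB^\Xi$. Propositions \ref{3.2} and \ref{4.2} provide an element $\tilde u\in(V\otimes\widetilde U)^K$. We claim that it is $W$ invariant.

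Suppose $\lambda(h_i)+1$ is a positive integer, and set $\mu=s_i.\lambda$. Since $T_\lambda$ restricts to $T_\mu$, we have
$$\tilde u(s_i.\mu)v_\mu=\tilde u(\mu)v_\mu\quad\text{in }V\otimes\sM(\mu).$$
Both sides are polynomial in $\mu$, so this holds for all $\mu\in\fh^*$. Both operators are $\fk$ maps. They therefore agree on $\sM(\mu)$, and hence on $L(\mu)$. By the faithfulness in \ref{4.1} we get $s_i.\tilde u=\tilde u$, which proves the claim.

Thus $\tilde u$ is an element $u$ of $(V\otimes U(\fg))^K$. It satisfies $\Phi(u)(\lambda)v_\lambda=b(\lambda)v_\lambda$ for all $\lambda$. By Lemma \ref{2.1}(ii), $\Phi(u)=b$.
\end{proof}

\section{The Harish-Chandra Map for a Pair of $K$-types}

For harmonic analysis the factor $U(\fk)$ must be specialized to a finite dimensional module. Only finitely many $\ft$ weights then occur, and the density arguments used above are no longer available. We work instead with the restricted roots.

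\subsection{}\label{5.1}

Fix finite dimensional $K$ modules $V,V'$. Set
$$P=U(\fg)\otimes_{U(\fk)}V',\qquad\sH=\Hom_K(V,P).$$
Let $\sE$ be the space of polynomial maps $\fa^*\rightarrow\Hom_M(V,V')$, and set $\rho_\fa=\rho|_\fa$. One has $P/\fn P=S(\fa)\otimes V'$. Given $D\in\sH$, compose it with the projection onto $P/\fn P$ and evaluate at $\lambda+\rho_\fa$. Call the result $\Psi(D)(\lambda)$. This defines the Harish-Chandra map $\Psi:\sH\rightarrow\sE$.

Symmetrization identifies $P$ with $S(\fp)\otimes V'$ as a filtered $K$ module. The Killing form identifies $S(\fp)$ with $\CC[\fp]$, and the orthogonal of $\fk+\fn$ is $\fa$. So the graded map associated to $\Psi$ is the restriction map
$$\Hom_K(V,\CC[\fp]\otimes V')\longrightarrow\Hom_M(V,V')\otimes\CC[\fa].$$
It is injective, since $K\fa$ is dense in $\fp$. Hence $\Psi$ is injective and preserves degrees.

\subsection{}\label{5.2}

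For a restricted root $\beta$, set $\fa_\beta=\ker\beta$. Let $\fl_\beta=\fk_\beta\oplus\fp_\beta$ and $K_\beta$ be the centralizers of $\fa_\beta$ in $\fg$ and in $K$.

Let $\Pi$ be the set of simple restricted roots, and take $\beta\in\Pi$. Let $\fn^\beta$ be the sum of the restricted root spaces of $\fn$ not lying in $\fl_\beta$. It is $K_\beta$ stable, and by the PBW theorem
$$P_\beta:=P/\fn^\beta P=U(\fl_\beta)\otimes_{U(\fk_\beta)}V'.$$
Thus $\Psi$ factors through a map
$$\Psi_\beta:\sH_\beta:=\Hom_{K_\beta}(V,P_\beta)\longrightarrow\sE.$$
As in \ref{5.1}, $\Psi_\beta$ is injective and preserves degrees, and its graded map is restriction from $\fp_\beta$ to $\fa$. We now describe its image $\sE_\beta$.

Let $\Omega_\fm$ be the Casimir element of $\fm$ for the Killing form of $\fg$. It acts diagonalizably on $\Hom_M(V,V')$ through its action on $V'$. Set
$$\omega_\beta(\lambda)=\frac{(\lambda,\beta)^2}{(\beta,\beta)}+\Omega_\fm,\qquad Y_\beta=\CC\times\fa_\beta^*.$$
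A function $\chi$ on $Y_\beta$ acts on maps $F:\fa^*\rightarrow\Hom_M(V,V')$ by
$$(\chi\cdot F)(\lambda)=\chi\big(\omega_\beta(\lambda),\lambda|_{\fa_\beta}\big)F(\lambda).$$

Let $\fp'_\beta$ be the orthogonal of $\fa_\beta$ in $\fp_\beta$. Let $\mathrm{Har}\subset S(\fp'_\beta)$ be the space of harmonic polynomials for the Killing form. The compact form of $K_\beta$ acts transitively on the unit sphere in the real form of $\fp'_\beta$, with stabilizer the compact form of $M$. By Frobenius reciprocity, $\Hom_{K_\beta}(V,\mathrm{Har}\otimes V')$ has dimension
$$r:=\dim\Hom_M(V,V').$$
Choose a homogeneous basis of this space, symmetrize it, and apply $\Psi_\beta$. This gives elements $\eta_{\beta,1},\ldots,\eta_{\beta,r}$ of $\sE$.

\begin{lemma} $\sE_\beta$ is a free $\CC[Y_\beta]$ module with basis $\eta_{\beta,1},\ldots,\eta_{\beta,r}$.
\end{lemma}

\begin{proof} Let $\Omega$ be the Casimir element of $\fl_\beta$. Both $\Omega$ and $S(\fa_\beta)$ act on $P_\beta$ and commute with $K_\beta$. The leading term of $\Omega$ is multiplication by the quadratic form $q\in S^2(\fp_\beta)$. One has
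$$S(\fp_\beta)=\CC[q]\otimes S(\fa_\beta)\otimes\mathrm{Har}.$$
So $\sH_\beta$ is free over $\CC[\Omega]\otimes S(\fa_\beta)$ on the symmetrized basis.

Let $\rho_\beta$ be the half sum, with multiplicities, of the positive restricted roots of $\fl_\beta$. Under $\Psi_\beta$ the action of $\Omega$ becomes multiplication by
$$(\lambda+\rho_\fa-\rho_\beta,\lambda+\rho_\fa-\rho_\beta)-(\rho_\beta,\rho_\beta)+\Omega_\fm.$$
Since $\beta$ is simple, $\rho_\fa-\rho_\beta$ is orthogonal to $\beta$. This expression therefore differs from $\omega_\beta(\lambda)$ by a polynomial in $\lambda|_{\fa_\beta}$. The lemma follows.
\end{proof}

\subsection{}\label{5.3}

\begin{prop} Let $E$ be a finite dimensional $K$ module and $f:\fa\rightarrow E^M$ a polynomial map. Suppose that for each $\beta\in\Pi$ it extends to a $K_\beta$ equivariant polynomial map $f_\beta:\fp_\beta\rightarrow E$. Then it extends to a $K$ equivariant polynomial map $\fp\rightarrow E$.
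\end{prop}

\begin{proof} The group $K_\beta$ contains a representative of the reflection in $\beta$. Hence $f$ is equivariant for the normalizer $M'$ of $\fa$ in $K$. By conjugation, an extension $f_\beta$ exists for every restricted root $\beta$.

Let $\fa^{\rm reg}$ be the complement of the root hyperplanes. We use the following facts from \cite{KR}. The map $K\times_{M'}\fa^{\rm reg}\rightarrow\fp$ is an open embedding. Every semisimple element of $\fp$ is $K$ conjugate to an element of $\fa$. The quotient map $\fp\rightarrow\fa/M'$ is flat.

By the first fact, $f$ extends to a $K$ equivariant rational map $\hat f$ on $\fp$, regular on $K\fa^{\rm reg}$. By flatness, the elements of $\fp$ whose semisimple part is conjugate into two distinct root hyperplanes form a closed set of codimension at least two. So it is enough to show that $\hat f$ is regular at each $x$ whose semisimple part $x_s$ lies in $\fa$ and on at most one root hyperplane.

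If $x_s\in\fa^{\rm reg}$, then $x=x_s$ and there is nothing to prove. Otherwise the centralizer of $x_s$ is some $\fl_\beta$. Then $x\in\fp_\beta$ and $\ad x$ is invertible on $\fg/\fl_\beta$. It follows that $[\fk,x]+\fp_\beta=\fp$, so the action map $K\times\fp_\beta\rightarrow\fp$ is smooth at $(1,x)$.

The pullback of $\hat f$ agrees with the regular map $(k,y)\mapsto kf_\beta(y)$ on the dense set $K\times K_\beta\fa^{\rm reg}$. Regularity descends along a smooth map, so $\hat f$ is regular at $x$.
\end{proof}

\subsection{}\label{5.4}

\begin{thm} $\Psi$ is a bijection of $\Hom_K(V,U(\fg)\otimes_{U(\fk)}V')$ onto
$$\bigcap_{\beta\in\Pi}\sE_\beta=\bigcap_{\beta\in\Pi}\ \bigoplus_{j=1}^r\CC[Y_\beta]\cdot\eta_{\beta,j}.$$
\end{thm}

\begin{proof} By \ref{5.1} and \ref{5.2}, only surjectivity remains. Let $F$ be an element of the intersection, of degree $d$. Each $\Psi_\beta$ preserves degrees. So the leading term of $F$ satisfies the hypothesis of Proposition \ref{5.3}, with $E=\Hom(V,V')$.

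That leading term is thus the restriction of an element of $\Hom_K(V,S^d(\fp)\otimes V')$. Let $D\in\sH$ be its symmetrization. Then $F-\Psi(D)$ lies in the intersection and has degree less than $d$. We conclude by induction on $d$.
\end{proof}

\section{The Paley-Wiener Theorem}

\subsection{}\label{6.1}

Let $G_\RR=N_\RR A_\RR K_\RR$ be a connected semisimple Lie group with finite centre and Lie algebra $\fg_\RR$. Take $K$ to be the complexification of $K_\RR$, and set $M_\RR=M\cap K_\RR$.

For a simple $M_\RR$ module $\sigma$, let $I_\sigma$ be the space of $K_\RR$-finite functions $w:K_\RR\rightarrow\sigma$ with $w(mk)=mw(k)$ for $m\in M_\RR$. For $\lambda\in\fa^*$, extend such a function to $G_\RR$ by $w(nak)=a^{\lambda+\rho_\fa}w(k)$. Right translation defines the principal series representation $\pi_{\sigma,\lambda}$, whose space of $K_\RR$-finite vectors is $I_\sigma$.

A family $\phi(\sigma,\lambda)\in\End I_\sigma$ is said to be \textit{of Paley-Wiener type} if it has the following two properties. Only finitely many pairs of $K$-types occur in it. Each of its matrix entries, as a function of $\lambda$, is the Fourier-Laplace transform of an element of $C_c^\infty(\fa_\RR)$.

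An \textit{Arthur-Campoli relation} is a finite sum
$$R(\phi)=\sum_k\partial_k\langle\phi(\sigma_k,\lambda)w_k,w'_k\rangle\big|_{\lambda=\lambda_k}$$
which vanishes on the family $\pi_{\sigma,\lambda}(g)$ for every $g\in G_\RR$. Here $w_k,w'_k\in I_{\sigma_k}$, and $\partial_k$ is a constant coefficient differential operator on $\fa^*$.

Arthur's theorem \cite{A} (see \cite{BS,BSo} for this formulation) is the following.

\medskip

\textit{The Fourier transform $f\mapsto(\pi_{\sigma,\lambda}(f))$ is a bijection from the left and right $K_\RR$-finite elements of $C_c^\infty(G_\RR)$ onto the families of Paley-Wiener type annihilated by all Arthur-Campoli relations.}

\subsection{}\label{6.2}

Let $V,V'$ be simple $K$ modules. By Frobenius reciprocity the $V$-isotypic part of $I_\sigma$ is $V\otimes\Hom_M(V,\sigma)$. Consider the block of $\phi(\sigma,\lambda)$ from the $V'$-isotypic part to the $V$-isotypic part, for all $\sigma$ at once. It is an element of
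$$\Hom(V',V)\otimes\Hom_M(V,V'),$$
where $S\otimes S'$ acts by $v'\otimes t\mapsto Sv'\otimes(t\circ S')$. Applying a linear form to the first factor gives a map $F:\fa^*\rightarrow\Hom_M(V,V')$. We call these maps the \textit{components} of $\phi$ of type $(V,V')$.

Let $\widehat\sE$ be the space of entire maps $\fa^*\rightarrow\Hom_M(V,V')$, with the topology of locally uniform convergence. It contains $\sE$ as a dense subspace.

Call a linear form on $\sE$ \textit{local} if it vanishes on an $S(\fa)$ submodule of finite codimension. Equivalently, it is a finite linear combination of derivatives of matrix entries at points. A local form has a unique continuous extension to $\widehat\sE$. For a subspace $\sE'\subset\sE$, let $\sE'^\perp$ denote the space of local forms vanishing on $\sE'$.

\begin{lemma} A family of Paley-Wiener type satisfies the Arthur-Campoli relations if and only if, for all simple $V,V'$, its components of type $(V,V')$ are annihilated by $\Psi(\sH)^\perp$.
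\end{lemma}

\begin{proof} The space of Arthur-Campoli relations is stable under $K_\RR\times K_\RR$. It is therefore spanned by relations involving a single block $(V,V')$.

For any sum $R$ of the shape in \ref{6.1}, the function $g\mapsto R(\pi(g))$ is real analytic on the connected group $G_\RR$. So it vanishes if and only if $R(\pi(u))=0$ for all $u\in U(\fg)$. It remains to show that the $(V,V')$ blocks of the $\pi(u)$ form the space $\Hom(V',V)\otimes\Psi(\sH)$.

An element $t\in\Hom_M(V',\sigma)=\Hom_K(V',I_\sigma)$ extends to a $\fg$ map $\tilde t$ from $P$ to $\pi_{\sigma,\lambda}$. Follow $\tilde t$ by evaluation at the identity. The resulting map kills $\fn P$, and for $p\in S(\fa)$ it sends $p\otimes v'$ to $p(\lambda+\rho_\fa)t(v')$. Hence for $D\in\sH$ the $K$ map $\tilde t\circ D$ corresponds to $t\circ\Psi(D)(\lambda)$.

The $V$-isotypic part of $P$ is $V\otimes\sH$. Projecting $v'\mapsto u\otimes v'$ onto it gives an element of $\Hom(V',V)\otimes\sH$. By the previous paragraph, its image under $\Id\otimes\Psi$ is the block of $\pi(u)$. Finally $U(\fk)$ maps onto $\End V'$. So every linear map $V'\rightarrow P$ has the form $v'\mapsto u\otimes v'$, and every element of $\Hom(V',V)\otimes\sH$ occurs.
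\end{proof}

\subsection{}\label{6.3}

The next result says that the Arthur-Campoli relations are generated in real rank one.

\begin{prop} $\Psi(\sH)^\perp=\sum_{\beta\in\Pi}\sE_\beta^\perp$.
\end{prop}

\begin{proof} The algebra $Z=Z(\fg)$ acts on $P$ by endomorphisms commuting with $\fg$ and $K$. It therefore acts on $\sE$, and $\Psi(\sH)$ and the $\sE_\beta$ are submodules.

The action of $Z$ on $P/\fn P$ factors through the centre of $U(\fm\oplus\fa)$. That centre contains $S(\fa)$ and is finite over $Z$. So $\sE$ is finitely generated over each of the commuting algebras $Z$ and $S(\fa)$. It follows that a linear form on $\sE$ is local if and only if it kills $J\sE$ for some ideal $J$ of finite codimension in $Z$.

By Theorem \ref{5.4}, the module $N=\sE/\Psi(\sH)$ embeds diagonally in $N'=\oplus_\beta\,\sE/\sE_\beta$. Take $R\in\Psi(\sH)^\perp$, viewed as a form on $N$ killing $JN$. By the Artin-Rees lemma, $J^nN'\cap N\subset JN$ for $n$ large. Hence $R$ extends to a form on $N'$ killing $J^nN'$.

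The components $R_\beta$ of this extension lie in $\sE_\beta^\perp$, and $R=\sum R_\beta$. The opposite inclusion is clear.
\end{proof}

\subsection{}\label{6.4}

\begin{lemma} An element $F\in\widehat\sE$ is annihilated by $\sE_\beta^\perp$ if and only if $F=\sum_j\chi_j\cdot\eta_{\beta,j}$ for some entire functions $\chi_j$ on $Y_\beta$.
\end{lemma}

\begin{proof} Such a sum is a limit of elements of $\sE_\beta$, so it is annihilated by $\sE_\beta^\perp$.

For the converse, choose a basis $e_1,\ldots,e_r$ of $\Hom_M(V,V')$ consisting of eigenvectors of $\Omega_\fm$. Split functions of $\lambda$ into their even and odd parts under the reflection in $\beta$. One sees that the $2r$ elements $e_j$ and $(\lambda,\beta)e_j$ form a basis of $\sE$ over $\CC[Y_\beta]$. They also form a basis of $\widehat\sE$ over the entire functions on $Y_\beta$, and the coordinates depend continuously on the element of $\widehat\sE$.

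Take $y\in Y_\beta$, with maximal ideal $\fq\subset\CC[Y_\beta]$ and ring of holomorphic germs $\sO_y$. The subspace $\fq^n\sE$ is an $S(\fa)$ submodule of finite codimension. So every linear form on $\sE/(\sE_\beta+\fq^n\sE)$ lies in $\sE_\beta^\perp$.

If $F$ is annihilated by $\sE_\beta^\perp$, its germ at $y$ therefore lies in $\sum_j\sO_y\,\eta_{\beta,j}+\fq^n\sO_y^{2r}$ for all $n$. By Krull's intersection theorem it lies in $\sum_j\sO_y\,\eta_{\beta,j}$.

By Lemma \ref{5.2} the $2r\times r$ coordinate matrix of the $\eta_{\beta,j}$ has a non-zero maximal minor. The local coefficients are thus unique, and they patch to entire functions $\chi_j$.
\end{proof}

\subsection{}\label{6.5}

\begin{thm} Let $G_\RR$ be any connected semisimple Lie group with finite centre, and $\phi$ a family of Paley-Wiener type. The following are equivalent.

(i) $\phi$ is the Fourier transform of a left and right $K_\RR$-finite element of $C_c^\infty(G_\RR)$.

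(ii) For each component $F$ of $\phi$ and each simple restricted root $\beta$, there are entire functions $\chi_j$ on $Y_\beta$ such that
$$F(\lambda)=\sum_{j=1}^r\chi_j\big(\omega_\beta(\lambda),\lambda|_{\fa_\beta}\big)\,\eta_{\beta,j}(\lambda). \eqno{(7)}$$
\end{thm}

\begin{proof} By Arthur's theorem and Lemma \ref{6.2}, (i) says that each component is annihilated by $\Psi(\sH)^\perp$. By Proposition \ref{6.3} this means that it is annihilated by each $\sE_\beta^\perp$. Now apply Lemma \ref{6.4}.
\end{proof}

\subsection{}\label{6.6}

Suppose $\fg_\RR$ is split. Then $\fa=\fh$, the group $M$ is finite, and every $i\in I$ is real.

Let $F$ be a component of type $(V,V')$ and fix $i$. Let $F^i_{c,c'}(\lambda)$ be the block of $F(\lambda)$ from the $c$-eigenspace of $z_i$ in $V$ to the $c'$-eigenspace of $z_i$ in $V'$. It vanishes unless $c-c'\in2\mathbb Z$, because $\exp(\pi\sqrt{-1}\,z_i)\in M$. Write $c-c'=2\epsilon k$, with $k\geq0$ and $\epsilon=\pm1$.

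\begin{cor} For $\fg_\RR$ split, a family of Paley-Wiener type is a Fourier transform if and only if, for all its components $F$ and all $i,c,c'$ as above, the function
$$F^i_{c,c'}(\lambda)\Big/\prod_{j=0}^{k-1}\big(\lambda(h_i)+1+\epsilon c'+2j\big) \eqno{(8)}$$
is entire and invariant under $\lambda\mapsto s_i\lambda$.
\end{cor}

\begin{proof} Take $\beta=\alpha_i$. Since $\Omega_\fm=0$, the entire functions on $Y_\beta$ act as the $s_i$ invariant entire functions of $\lambda$.

The space $\fp'_\beta$ has the basis
$$X_\epsilon=h_i-\epsilon\sqrt{-1}\,(x_i+y_i)=h_i+\epsilon z_i-2\epsilon\sqrt{-1}\,x_i,\qquad\epsilon=\pm1.$$
One has $[z_i,X_\epsilon]=2\epsilon X_\epsilon$, and the powers $X_\epsilon^k$ span $\mathrm{Har}$. If $z_iv'=c'v'$, then induction on $k$ gives
$$X_\epsilon^k\otimes v'\equiv\prod_{j=0}^{k-1}(h_i+\epsilon c'+2j)\otimes v'\quad\text{modulo }x_iP_\beta.$$
The value of this product at $\lambda+\rho$ is the denominator in $(8)$.

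Thus the stated condition for $i$ says that $F$ is a combination, with $s_i$ invariant entire coefficients, of the images of the $z_i$ equivariant maps $V\rightarrow\mathrm{Har}\otimes V'$. Now $K_\beta=M\exp(\CC z_i)$ and $F$ is $M$ invariant. Averaging over $M$ shows that this condition is equivalent to $(7)$.
\end{proof}

\section{Added Remarks}

\subsection{}\label{7.1}

Here is an example of Theorem \ref{4.3} in rank two. Take $\fg_\RR=\mathfrak{sl}(3,\RR)$ and $V$ trivial. Let $J_1,J_2,J_3$ be the infinitesimal rotations about the coordinate axes, scaled so that $[J_1,J_2]=\sqrt{-1}\,J_3$ and cyclically. We may take $z_1=J_3$ and $z_2=J_1$.

Let $\nu_1,\nu_2,\nu_3$ be the coordinates of $\lambda+\rho$, with sum zero. Let $T$ be the symmetrization of $J_1J_2J_3$, and set
$$b=\nu_1J_1^2+\nu_2J_2^2+\nu_3J_3^2-\sqrt{-1}\,T\in\sB.$$
For $i=1$, with $J_\pm=J_1\pm\sqrt{-1}\,J_2$, one finds
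$$b_0=\tfrac12(\nu_1+\nu_2)(J_1^2+J_2^2)+\nu_3J_3^2,\qquad b_{\pm1}=\tfrac14J_\pm^2\,(h_1\mp z_1).$$
So $b$ is $\xi_1$ invariant, and by cyclic symmetry it is $\xi_2$ invariant. It is therefore the image of an element of $U(\mathfrak{sl}(3))^{SO(3)}$. The verification takes place entirely in $U(\fk)\otimes S(\fa)$.

\subsection{}\label{7.2}

Take $\fg=\fg'\times\fg'$ with $\fk$ the diagonal, and let $V'$ be trivial. Then $P=U(\fg')$ and $\Psi$ is the usual Harish-Chandra map, up to a shift and a rescaling of the variable. The $\eta_{\beta,j}$ are given by the products $\psi_{n,i}$ of \cite[2.2]{J}, and Theorem \ref{5.4} becomes \cite[Thm. 2.4]{J}.

\subsection{}\label{7.3}

Theorems \ref{4.3} and \ref{5.4} are of a different nature. The latter reduces a question to real rank one. The former reduces a question to single roots of $(\fg,\fh)$, and so has content already in real rank one. There it gives one proof for all the cases treated in \cite{T,BCT1,BCT2,BCT3}.

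\subsection{}\label{7.4}

Two questions are left open. Theorem \ref{4.3} describes $U(\fg)^K$ by equations, and does not provide generators. Also, the $\eta_{\beta,j}$ result from a finite computation in a subalgebra of real rank one, but we have put them in closed form only for split groups. It would be useful to have such formulae for the other algebras of real rank one.

\end{document}
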